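\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\nc}{\newcommand}
\nc{\R}{\mathbb R}\nc{\Z}{\mathbb Z}
\nc{\cH}{\mathcal H}\nc{\cY}{\mathcal Y}\nc{\cZ}{\mathcal Z}
\nc{\sK}{\mathsf K}\nc{\sH}{\mathsf H}\nc{\sm}{\mathsf m}
\nc{\les}{\lesssim}\nc{\lea}{\lessapprox}
\nc{\la}{\langle}\nc{\ra}{\rangle}
\nc{\eps}{\varepsilon}\nc{\vr}{\varrho}\nc{\ol}{\overline}
\nc{\re}{\operatorname{Re}}\nc{\im}{\operatorname{Im}}

\begin{document}

\title[Non-uniqueness for the Zakharov system]{Non-uniqueness in the Energy Space for the Zakharov System in a Ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper concerns the Zakharov system in a ball of $\R^3$, with homogeneous Dirichlet conditions and no forcing. For a dense set of small radii we construct arbitrarily small initial data, smoother than the energy space, which launch a continuum of solutions. These solutions are continuous in the energy space, conserve mass and energy, and are limits of regular solutions. Thus a smooth convex boundary makes the system ill--posed in a class where it is unconditionally well--posed on $\R^3$.
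\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the initial-boundary value problem for the 3d Zakharov system
\begin{equation}\label{ZS}
\left\{\begin{array}{l}
iu_t+\Delta u=nu,\quad x\in B_R,\ t>0,\\
n_{tt}-\Delta n=\Delta(|u|^2),\quad x\in B_R,\ t>0,\\
(u,n,n_t)|_{t=0}=(u_0,n_0,n_1),\qquad u=n=0\ \text{ on }\partial B_R,
\end{array}\right.
\end{equation}
where $B_R\subset\R^3$ is the ball of radius $R$. Let $D$ be the square root of the Dirichlet Laplacian and let $\cH^s$ be the space with norm $\|D^sf\|_{L^2}$. The system formally conserves the mass $\|u\|_{L^2}^2$ and the energy
$$\int|\nabla u|^2+\tfrac12n^2+\tfrac12|D^{-1}n_t|^2+n|u|^2\,dx,$$
and it is energy subcritical.

On $\R^3$ the local theory is well understood. Ozawa and Tsutsumi \cite{OTs} treated data in $H^2\times H^1\times L^2$. Bourgain and Colliander \cite{BC} proved well--posedness in the energy space $H^1\times L^2\times H^{-1}$. The regularity was lowered in \cite{GTV}, and in \cite{BH} to $H^s\times H^{s-\frac12}\times H^{s-\frac32}$, $s>0$. Masmoudi and Nakanishi \cite{MN} showed that uniqueness in the energy space needs no auxiliary norm.

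Much less is known in the presence of a boundary. On planar domains, uniqueness holds one derivative above the energy space \cite{CS,OTo}; see \cite{KO,Sh} for related systems. Erdo\u{g}an and Tzirakis constructed low regularity solutions on the half line \cite{ET1} and on the half--plane \cite{ET2}. In \cite{ET2} the solution is the unique fixed point of an integral equation which involves an extension of the data. They leave open whether the initial and boundary data alone determine it.

We ask the same question for a curved boundary in the physical dimension, and we show that the answer is negative. We use a demanding notion of solution.

\begin{definition}
An energy solution of \eqref{ZS} on $[0,T]$ is a distributional solution with $(u,n,n_t)\in C([0,T];\cH^1\times L^2\times\cH^{-1})$ whose mass and energy are constant.
\end{definition}

Our first theorem shows that energy solutions are not unique.

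\begin{theorem}\label{thm:main}
There are $R_0>0$ and a dense set of radii $R\in(0,R_0)$ with the following property. For every $1\le s<\frac{13}{12}$ there are arbitrarily small data in $\cH^s\times\cH^{s-\frac12}\times\cH^{s-\frac32}$ for which \eqref{ZS} has a continuum of energy solutions in
\begin{equation}\label{class}
C([0,R^2];\cH^s\times\cH^{s-1}\times\cH^{s-2}).
\end{equation}
Two of these solutions differ on every interval $[0,\tau]$, $\tau>0$.
\end{theorem}

\begin{rmk}
After scaling to the unit ball, $R$ becomes the speed of sound. We use this parameter to tune infinitely many resonances, and we make no claim for the other radii. The instability behind the theorem has bounded growth rate for $s\geq\frac{13}{12}$, but we do not prove that this exponent is the threshold for uniqueness.
\end{rmk}

Requiring approximability by smoother solutions does not restore uniqueness. The regular solutions in the next statement are defined in Section~\ref{sec:sol}. They are unique, and they have $(u,n)\in H^4\times H^2$.

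\begin{theorem}\label{thm:ill}
Each solution constructed in Theorem~\ref{thm:main} is a limit in \eqref{class} of regular solutions whose data converge in $\cH^s\times\cH^{s-\frac12}\times\cH^{s-\frac32}$. Hence the flow of regular solutions has no continuous extension from any neighborhood of zero in this space to distributions on $(0,\tau)\times B_R$, for any $\tau>0$.
\end{theorem}

The proof rests on the classical decay instability of plasma physics, in which a Langmuir wave $\Phi$ decays into a backscattered wave $\Psi$ and a sound wave $X$. We take all three to be whispering gallery modes of frequency $\sim K$, concentrated in a $K^{-2/3}\times K^{-1/2}$ tube along the equator. If $\Phi$ has amplitude $K^{-s}$, the growth rate is $K^{\frac12}K^{\frac7{12}}K^{-s}$, which is unbounded for $s<\frac{13}{12}$. Our data contain a lacunary sequence of such triads, each placed near its stable manifold. For one solution no triad decays too early. For another, a chain of decays arrives from infinite frequency: each decay displaces the density $|u|^2$, and the resulting sound field pushes the next triad off its stable manifold.

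Without a force, an instability cannot be switched off. After a triad decays we cannot predict its motion, and this motion might cancel the signal already sent. We deal with this in two steps. First, an arithmetic choice of the modes, together with a discrete rotation symmetry, keeps the solution near the span of the triad through many instability times. Second, the signal is, to leading order, the integral of the mass of the decay product against a positive kernel. Therefore it cannot cancel.

Several ingredients have precedents. Burq, G\'erard and Tzvetkov \cite{BGT1,BGT2} used concentrating eigenfunctions to disprove uniform continuity of nonlinear Schr\"odinger flows. Passing a signal down from infinite frequency goes back to Pli\'s \cite{Pl}. For fluids, instability yields non-uniqueness with a force in \cite{V,ABC}, and lacunary data yield it without a force in \cite{Pa,CP}. We also use time differentiation as in \cite{OTs}, insertion of low modes as in \cite{OTi}, a Melnikov type integral, and topological shooting as in \cite{CMM}.

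The paper is arranged as follows. Section 2 sets up regular solutions, the data, and a decomposition of the solution into levels. Section 3 contains the estimates for the linearized system. Section 4 is the core of the argument: it controls each level and shows that a decay at one level forces a decay at the level below. The theorems are proved in Section 5. Section 6 is an Appendix on the eigenfunctions of the ball.

\subsection{Notation}
From now on we work in the unit ball, and $d=1-|x|$. We write $\|f\|$ for the $L^2$ norm, $\|f\|_\infty$ for the sup norm, $\|f\|_s=\|D^sf\|$, and $\la f,g\ra=\int f\bar g$. We set $\cZ=L^2\times\cH^{-1/2}$. By Hardy's inequality, $\|f\|_{-s}\les\|d^sf\|$ for $0\le s\le1$.

For dyadic $\nu$ let $P_\nu=1_{[\nu,2\nu)}(D)$. For $\nu\geq1$ let
$$[\phi]_\nu=\|\phi\|_\infty+\nu^{-1}\|\nabla\phi\|_\infty+\nu^{-2}\|\Delta\phi\|_\infty,\qquad\|f\|_{s,\nu}=\|(1+D/\nu)^sf\|.$$
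By the Leibniz rule and interpolation,
\begin{equation}\label{mult}
\|\phi f\|_s\les\nu^s[\phi]_\nu\|f\|_{s,\nu},\qquad0\le s\le2.
\end{equation}
A function has angular momentum $\sm$ if $\partial_\varphi f=i\sm f$, where $\varphi$ is the azimuth. The normalized eigenfunctions of $D$ are $R_{l,p}(|x|)Y(x/|x|)$, where $Y$ is a spherical harmonic of degree $l$. The eigenvalue $\lambda_{l,p}$ is the $p$th positive zero of $J_{l+1/2}$.

\section{Notion of a solution}\label{sec:sol}

Replace $(u,n)$ by $(Ru,R^2n)(R^2t,Rx)$, and put $c=R<1$ and $N=n+i(cD)^{-1}n_t$. Then \eqref{ZS} becomes the case $g=0$ of
\begin{equation}\label{Z}
iu_t+\Delta u=nu,\qquad iN_t=cD(N+|u|^2+g),\qquad n=\re N,
\end{equation}
on the unit ball, for $0\le t\le1$. We also need the linearization at a pair $(U,N)$, with sources:
\begin{equation}\label{L}
\begin{aligned}
iw_t+\Delta w&=nw+m'U+f,\qquad m'=\re M',\\
iM'_t&=cD\big(M'+2\sH\re(\bar Uw)+g\big).
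\end{aligned}
\end{equation}
Here $\sH$ is the identity or a spectral projection. A solution is \emph{regular} if
$$\cY(u,N)=\|u\|_{H^4}+\|u_t\|_2+\|u_{tt}\|+\|N\|_2+\|N_t\|_1$$
is bounded in time.

\begin{lemma}\label{lem:reg}
Let $\sK\geq2$.

i) Let $(u,N)$ be a regular solution of \eqref{Z} with $\|u\|_{L^2_tL^\infty}\le1$ and $\|g\|_2+\|g_t\|_2\le1$. If $\cY(u,N)\le\sK$ at $t=0$, then $\cY(u,N)\le\sK^C$.

ii) If $\cY(U,N)\le\sK$, $\|U\|_\infty\le1$, $\sH=1$ and $f=g=0$, then solutions of \eqref{L} satisfy
$$\cY(w,M')(t)\le\sK^C\Big(\cY(w,M')(t_0)+\sup_{[t,t_0]}\|(w,M')\|_\cZ\Big),\qquad t\le t_0.$$
\end{lemma}

\begin{proof}
Differentiate the equations in time. The real potential drops out of the $L^2$ estimates, so
$$\tfrac{d}{dt}\|u_t\|\le\|N\|_1\|u\|_\infty,\qquad\tfrac{d}{dt}\|N\|_1\les\|u\|_\infty\|u\|_2+1,$$
and $\|u\|_2\le\|u_t\|+\|N\|\|u\|_\infty$. Gronwall's inequality and $\|u\|_\infty\les\|u\|^{1/4}\|u\|_2^{3/4}$ bound $\|u_t\|$, $\|N\|_1$ and $\|u\|_2$ by $\sK^C$. For $Y=\|u_{tt}\|+\|N_t\|_1$ we then have
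$$\dot Y\le\|n_{tt}u+2n_tu_t\|+2\|\bar uu_t\|_2+1\le C\|u\|_\infty Y+\sK^C(1+Y)^{3/4}.$$
The equations bound the rest of $\cY$.

For ii), let $Y=\|w_{tt}\|+\|M'_t\|_1$. Then
$$|\dot Y|\le\|n_{tt}w+2n_tw_t+m'_{tt}U+2m'_tU_t+m'U_{tt}\|+2\|\bar U_tw+\bar Uw_t\|_2.$$
The terms $m'_{tt}U$ and $\bar U\Delta w_t$ contribute $CY$, up to lower order. By interpolation, every other term is at most $\sK^C\|(w,M')\|_\cZ^\vartheta\cY(w,M')^{1-\vartheta}$ for some $\vartheta>0$. Young's and Gronwall's inequalities finish the proof.
\end{proof}

These bounds also hold for Galerkin approximations. So, in the usual way, finite sums of eigenfunctions give regular solutions, which continue as long as the hypotheses of i) hold. Uniqueness follows from \eqref{rel} below.

We use two results on domains. The first is Sogge's bound \cite[Theorem 1.1]{So}:
\begin{equation}\label{sogge}
\|1_{[\lambda,\lambda+1]}(D)f\|_\infty\les\lambda\|f\|,\qquad\lambda\geq1.
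\end{equation}
The second is \cite[Theorem 2.1]{BSS}: if $2<p<\infty$, $\frac1p+\frac1q=\frac12$, $|I|=\nu^{-1}$ and $v=P_\nu v$, then
$$\|v\|_{L^p_IL^q}\les\nu^{\frac1p}\big(\nu^{\frac12}\|v\|_{L^2_IL^2}+\nu^{-\frac12}\|iv_t+\Delta v\|_{L^2_IL^2}\big).$$
Apply H\"older's inequality in time, sum over intervals, and take $q$ large. For every $\vartheta>0$ we get, on any interval of length at most one,
\begin{equation}\label{str}
\|P_\nu v\|_{L^2L^\infty}\les_\vartheta\nu^\vartheta\big(\nu\|P_\nu v\|_{L^\infty L^2}+\|P_\nu(iv_t+\Delta v)\|_{L^2L^2}\big).
\end{equation}

\begin{prop}\label{prop:global}
Let $g=0$. A regular solution whose data are small in $\cH^{21/20}\times\cH^{1/20}$ exists on $[0,1]$. For $1<s<2$ it satisfies
$$\|u(t)\|_s+\|N(t)\|_{s-1}\les_s\|u(0)\|_s+\|N(0)\|_{s-1}.$$
\end{prop}

\begin{proof}
By continuity we may assume that $\|u\|_{L^2L^\infty}\le1$ and that $\|N\|_{1/20}$ is small. Then $H=-\Delta+n$ satisfies $\la Hf,f\ra\sim\|f\|_1^2$ and $\|Hf\|\sim\|f\|_2$. Set
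$$u^\flat=\nu^2(H+\nu^2)^{-1}u,\qquad u^\sharp=u-u^\flat.$$
We have $Hu^\flat=\nu^2u^\sharp$. The maximum principle and the resolvent identity give $\|u^\flat\|_\infty\le2\|u\|_\infty$. The quantity
$$E=\la H^2(H+\nu^2)^{-1}u,u\ra=\la(H+\nu^2)u^\sharp,u^\sharp\ra$$
satisfies $\dot E=\int n_t(|u|^2-|u^\flat|^2)$, because $H^2(H+\nu^2)^{-1}=H-\nu^2+\nu^4(H+\nu^2)^{-1}$.

Let $iN^\flat_t=cD(N^\flat+|u^\flat|^2)$ with data $1_{[0,\nu]}(D)N(0)$, and let $N^\sharp=N-N^\flat$. Then
$$\tfrac d{dt}\big(E+\tfrac12\|N^\sharp\|^2\big)=\int\re N^\flat_t\,(|u|^2-|u^\flat|^2)\les\|u\|_\infty\|N^\flat\|_1\|u^\sharp\|,$$
and $\frac d{dt}\|N^\flat\|_1\les\nu^2\|u\|_\infty\|u^\sharp\|$. Hence $E_\nu=E+\frac12\|N^\sharp\|^2+\nu^{-2}\|N^\flat\|_1^2$ obeys $E_\nu(t)\les E_\nu(0)$. It dominates $\|P_\nu u\|_1^2+\|P_\nu N\|^2$, and
$$E_\nu(0)\les\|\min(1,D/\nu)u(0)\|_1^2+\|\min(1,D/\nu)N(0)\|^2.$$
Multiplying by $\nu^{2s-2}$ and summing over dyadic $\nu$ gives the stated bound.

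For small $\vartheta$, the fractional Leibniz rule gives $\|nu\|_{2\vartheta}\les\|n\|_{1/20}(\|u\|_\infty+\|u\|_1)$. So \eqref{str} shows that $\|u\|_{L^2L^\infty}$ is small, which closes the argument.
\end{proof}

We turn to the data. Given integers $K>\ell$, let $L=K+\ell$. Let $Y_\Phi,Y_\Psi,Y_X$ be the normalized spherical harmonics obtained from
$$(x_1+ix_2)^K,\qquad x_3(x_1-ix_2)^{\ell-1},\qquad x_3(x_1+ix_2)^{L-1}.$$
Note that $Y_\Phi\ol{Y_\Psi}$ is a multiple of $Y_X$. A \emph{triad} consists of
$$\Phi=R_{K,1}Y_\Phi,\qquad\Psi=R_{\ell,2}Y_\Psi,\qquad X=R_{L,p_*}Y_X,$$
where $p_*$ is an absolute constant chosen in the Appendix. Denote the eigenvalues of $D$ on these functions by $\lambda_\Phi,\lambda_\Psi,\lambda_X$, and set
$$\omega=\lambda_\Phi^2-\lambda_\Psi^2,\qquad\kappa=\la\Phi\bar\Psi,X\ra,\qquad q=|\Psi|^2-|\Phi|^2.$$
Let $P$ be the orthogonal projection onto the span of $\Phi,\Psi$, and $P^\perp=1-P$. The \emph{window} is the interval $[\lambda_\Phi-\frac14,\lambda_\Phi+\frac14]$. The next lemma is proved in the Appendix.

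\begin{lemma}\label{lem:triad}
For every small $\eps>0$ there are integers $h,Q$ as follows. For all $c_*\in(0,\eps)$ and all large $K_*$ there is a triad with $K_*\le K\le2K_*$ and $K-\ell\sim K^{1/3}$ such that:

i) $|\omega/\lambda_X-c_*|\les K^{-1/3}$ and $\kappa\sim K^{7/12}$. The angular momenta of $\Phi,\Psi$ lie in $h+Q\Z$, and that of $X$ lies in $Q\Z$.

ii) Let $\mathsf w=\exp(-K^{2/3}d-K^{1/2}|x_3|/|x|)$. For $E\in\{\Phi,\Psi,X\}$,
$$|E|+K^{-1}|\nabla E|\les K^{7/12}\mathsf w,\qquad\|\phi E\|\le K^{-2/3+o(1)}\|\phi\|_2.$$

iii) If $f$ has spectrum in the window and angular momenta in $h+Q\Z$, and $Pf=0$, then $\|\mathsf wf\|\le\eps^2\|f\|$.

iv) If $F$ is a radial function times $Y_X$ or $\ol{Y_X}$, then $P^\perp(F\Phi)$ and $P^\perp(F\Psi)$ have no spectrum in the window.

The implicit constants do not depend on $\eps$.
\end{lemma}

Fix a large absolute constant $A$, and put $R_0=\eps=A^{-5}$. Given $c_0\in(0,\eps)$, choose triads inductively, with $K_1$ large and $K_j^A\le K_{j+1}\le2K_j^A$. The $j$th triad has target $c_*=c_{j-1}$, and $c_j:=\omega_j/\lambda_{X_j}$. The $c_j$ converge to a number $c$ with $|c-c_j|\les K_{j+1}^{-1/3}$. Thus
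\begin{equation}\label{res}
|\omega_j-c\lambda_{X_j}|\le K_j^{-1}\quad\text{for all }j.
\end{equation}
Such numbers $c$ are dense in $(0,R_0)$, and we fix one of them. After discarding finitely many triads, we may take $K_1$ as large as we like, depending on $c$ and $A$. The symbol $o(1)$ refers to $K_1\to\infty$, uniformly in $j$. Set $K_0=K_1^{1/A}$ and
\begin{gather*}
\gamma_j=\log^3K_j,\qquad T_j=\frac{5\log K_j}{\gamma_{j-1}},\qquad\eta_j=K_j^{-1/16},\qquad\delta_j=K_j^{-7/4},\\
\beta_j=\sqrt{2c\lambda_{X_j}},\qquad\sigma_j=\frac{2\gamma_j}{\kappa_j\beta_j}\sim c^{-1/2}\gamma_jK_j^{-13/12}.
\end{gather*}
Then $2T_{j+1}<T_j<1$ and $\gamma_jT_j\le6A^4\log K_{j-1}$.

We drop the index $j$ when it is fixed. At level $j$, the notation $X\lea Y$ means $X\le K_{j-1}^CY$, with $C$ a numerical constant independent of $A$. This absorbs logarithms, powers of $c$, and factors $K^{o(1)}$. We take $A$ so large that each of the finitely many factors $K_{j-1}^C$ below is at most $K_j^{1/1000}$. Constants denoted by $C$ or implied by $\les$ do not depend on $A$ or $c$.

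For $J\geq1$ and $\zeta\in\mathbb C^J$ with $|\zeta_j|\le K_j^{-1/6}$, take
\begin{equation}\label{data}
u(0)=\sum_{j\le J}\sigma_j(\Phi_j+\eta_j\Psi_j),\qquad N(0)=-i\sum_{j\le J}\sigma_j\beta_j(\zeta_j-\eta_j)X_j.
\end{equation}
These data are $o(1)$ in $\cH^s\times\cH^{s-1/2}$ for each $s<\frac{13}{12}$, uniformly in $J$ and $\zeta$. Let $(u,N)$ be the regular solution on $[0,1]$ given by Proposition~\ref{prop:global}. By uniqueness it is \emph{symmetric}, meaning that its two components have angular momenta in $h+Q\Z$ and in $Q\Z$, respectively. All pairs below are symmetric.

To separate the levels, define $S_j=(U_j,N_j)$, $j\le J$, as the solution of \eqref{Z} whose data are the first $j$ terms of \eqref{data}, with the source
$$g_j=\Pi_j(|u|^2-|U_j|^2),\qquad\Pi_j=1_{[0,\sK_j^4]}(D).$$
Here $\sK_j=K_j^C$ is the bound for $\cY$ that Lemma~\ref{lem:reg} i) gives for these data. Thus $N_j$ has the same low modes as $N$. Put $S_0=0$ and $\Pi_0=0$. The pairs $S_j$ are only a tool; $(u,N)$ itself is unforced.

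\begin{lemma}\label{lem:sync}
As long as $\|U_j\|_\infty\le1$, we have $\cY(S_j)\le\sK_j$ and
$$\|u-U_j\|_1+\|N-N_j\|+\|g_j\|_2+\|\partial_tg_j\|_2\le K_j^{-10}.$$
\end{lemma}

\begin{proof}
By continuity we may assume $\|g_j\|_2+\|\partial_tg_j\|_2\le1$, so that $\cY(S_j)\le\sK$. Let $w=u-U_j$, $M=N-N_j$ and $m=\re M$. Since $\Pi_jM=0$, the equations give
\begin{equation}\label{rel}
\begin{aligned}
&\frac d{dt}\int|\nabla w|^2+\tfrac12|M|^2+n|w|^2+2m\re(\bar U_jw)\\
&\qquad\qquad=\int\partial_t\re N_j\,|w|^2+2m\re(\partial_t\bar U_j\,w),\\
&\frac d{dt}\|w\|^2=2\im\int mU_j\bar w.
\end{aligned}
\end{equation}
We have $|\int\partial_t\re N_j|w|^2|\les\sK\|w\|\|w\|_1$. The other two terms on the right are $\les\sK\|m\|_{-1}\|w\|_1\le\sK^{-3}\|M\|\|w\|_1$. Add $\sK^2$ times the second identity to the first. Gronwall's inequality gives $\|w\|_1+\|M\|\les\sK K_{j+1}^{-1/13}$.

Finally, $\partial_t|u|^2=-2\operatorname{div}\im(\bar u\nabla u)$, and the same holds for $U_j$. Hence $\|g_j\|_2+\|\partial_tg_j\|_2\le\sK^C\|w\|_1$. The claim follows because $A$ is large.
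\end{proof}

\emph{Level $j$} of the solution is $(v,M)=S_j-S_{j-1}$. When $j$ is fixed we write $(U,n)$ for $(U_j,\re N_j)$ and $(U_-,n_-)$ for $(U_{j-1},\re N_{j-1})$. Decompose $v=\Theta+r$ and $M=F+\vr$, where
\begin{gather}
\Theta=Pv=\sigma\big(a(t)e^{-i\lambda_\Phi^2t}\Phi+b(t)e^{-i\lambda_\Psi^2t}\Psi\big),\label{Theta}\\
iF_t=cD\big(F+\sigma^2p(t)e^{-i\omega t}\Phi\bar\Psi\big),\label{F}
\end{gather}
with $p=a\bar b$ and $F(0)=M(0)$. Define $\mu$ by
\begin{equation}\label{mu}
F=-i\sigma\beta\mu(t)e^{-i\omega t}X+F^\perp,\qquad F^\perp\perp X.
\end{equation}
Initially $(a,b,\mu)=(1,\eta,\zeta_j-\eta)$ and $(r,\vr)=0$. With $\sH=1-\Pi_{j-1}$, the remainders solve
\begin{equation}\label{rem}
\begin{aligned}
ir_t+\Delta r&=P^\perp\big[nr+(\re\vr+\re F)(U_-+\Theta)+n_-\Theta\big],\\
i\vr_t-cD\vr&=cD\sH\big[2\re\big(\ol{(U_-+\Theta+r/2)}\,r+\bar U_-\Theta\big)+\{|\Theta|^2\}+g_j\big].
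\end{aligned}
\end{equation}
Braces mean that the term proportional to $\Phi\bar\Psi$ is deleted. We call the level \emph{admissible} on an interval if
\begin{equation}\label{adm}
|a|,|b|\le2,\qquad\|(r,\vr)\|_\cZ+K^{-2}\|r\|_2\le K^{1/100}\delta
\end{equation}
there.

\section{A priori linear estimates}

In this section we assume that the levels $1,\dots,j$ are admissible on an interval $[0,t^*]\subset[0,T_j]$. We begin with the explicit part of a level.

\begin{lemma}\label{lem:main}
If $\Theta$ has the form \eqref{Theta} with $|a|+|b|\lea1$, then for $0\le s\le2$,
\begin{equation}\label{Tb}
\|\Theta\|_s\lea K^{s-13/12},\qquad[\Theta]_K\lea K^{-1/2},\qquad\|\phi\Theta\|_s\lea K^s\delta\|\phi\|_2.
\end{equation}
If $F$ solves \eqref{F} with $|p|\lea1$ and $F(t_0)=O(\sigma\beta)X$, then $\|F\|_s\lea K^{s-7/12}$ for $s\le1$. If also $|\dot p|\lea1$, then
\begin{equation}\label{Fb}
\|F_t+i\omega F\|\lea K^{-\frac7{12}},\quad\|F^\perp\|\lea K^{-\frac{11}{12}},\quad\|dF\|\lea K^{-\frac54},\quad\|F\|_\infty\lea1.
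\end{equation}
\end{lemma}

\begin{proof}
The bounds \eqref{Tb} follow from Lemma~\ref{lem:triad} ii) and interpolation. For $s=2$ we estimate $\nabla\phi\cdot\nabla\Theta$ in $L^6\times L^3$.

The function $F$ is a radial function times $Y_X$. So its spectrum consists of numbers $\lambda_{L,p}>L$, and those with $p\ne p_*$ are at distance $\gtrsim K^{1/3}$ from $\lambda_X$. For $s=0,1$ we have $\sigma^2\|D(\Phi\bar\Psi)\|_s\lea K^{s-7/12}$. Duhamel's formula gives the same bound for $e^{i\omega t}F$. When $|\dot p|\lea1$, it also gives this bound for the time derivative of $e^{i\omega t}F$, by \eqref{res}. The equation then yields $\|(D-\lambda_X)F\|_s\lea K^{s-7/12}$. Hence $\|F^\perp\|_s\lea K^{s-11/12}$ for $s=0,1,2$.

Since $\lambda_X-L\les K^{1/3}$ and $|x|^{-2}-1\geq d$,
$$L^2\|d^{1/2}F^\perp\|^2\le\|DF^\perp\|^2-L(L+1)\|F^\perp\|^2\lea K^{-1/2}.$$
The angular part of the Laplacian gives $\||x|^{-2}F^\perp\|\les L^{-2}\|F^\perp\|_2$. Integrating along rays, we obtain
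$$\|F^\perp\|_\infty^2\les K^{1/2}\||x|^{-2}F^\perp\|\|F^\perp\|_1\lea K^{-1/3}.$$
The component along $X$ is covered by Lemma~\ref{lem:triad} ii).
\end{proof}

\begin{lemma}\label{lem:adm}
We have $\|U\|_\infty+\|U\|_1+\|n\|_{L^3}=o(1)$, and
\begin{equation}\label{cons}
\begin{gathered}
\|\vr\|\le K^{-1},\qquad\|r\|_{1.51}+\|ir_t+\Delta r\|_{0.51}\le K^{-1/20},\\
\|\vr_t\|_{-3/2}\lea\|(r,\vr)\|_\cZ+\delta.
\end{gathered}
\end{equation}
Moreover, up to errors bounded by $K^{-1/4}$,
\begin{equation}\label{ode}
\dot a=-\gamma\mu b,\qquad\dot b=\gamma\bar\mu a,\qquad\dot\mu=\gamma a\bar b.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{adm}, $\|r\|_\infty\les K^{-1/4+1/100}$. Summing over the levels gives the bounds for $U$. In particular Lemma~\ref{lem:sync} applies.

The equation for $\mu$ follows from \eqref{res} and \eqref{F}. Next,
$$\sigma\dot a=-ie^{i\lambda_\Phi^2t}\big\la n_-v+(\re\vr)U+(\re F)U_-+(\re F)v,\Phi\big\ra.$$
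The first term is $\lea\delta$. The second is $\lea\|\vr\|_{-1/2}$, since $\|U\bar\Phi\|_{1/2}\lea1$. In the third, $F\bar\Phi$ and $\bar F\bar\Phi$ have angular momenta of size at least $K/2$, and four integrations by parts in $\varphi$ give $\lea K^{-4}$. The last term is at most $\|F\|\|v\|\|\Phi\|_\infty\lea\sigma$. The same holds for $b$. So $|\dot a|+|\dot b|\lea1$, and \eqref{Fb} is available. In the last term, $Fr$ now contributes $\lea\|r\|$ and $F^\perp\Theta$ contributes $\lea K^{-1/3}\sigma$. What remains gives \eqref{ode}, because $\gamma=\sigma\beta\kappa/2$.

The source in the equation for $M$ is $\sH(|v|^2+2\re(\bar U_-v)+g_j)$. By \eqref{mult}, \eqref{adm} and \eqref{Tb}, its $\cH^2$ norm is $\lea K^{5/12}$. So $\|M\|_1\lea K^{5/12}$, while $\|M\|_{-1/2}\lea K^{-13/12}$. Interpolation gives $\|M\|_s\lea K^{s-7/12}$ for $-\frac12\le s\le1$, and hence the bound for $\|n\|_{L^3}$. It also gives $\|\vr\|\le\|\vr\|_{-1/2}^{2/3}\|\vr\|_1^{1/3}\le K^{-1}$.

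Finally, $ir_t+\Delta r=P^\perp[n_-v+(\re M)(U_-+\Theta+r)]$ has $\cH^s$ norm $\lea K^{s-7/12}$ for $s=0,1$. The bound for $\vr_t$ follows from \eqref{rem} and $\||\Theta|^2\|_{-1/2}\les\|d^{1/2}|\Theta|^2\|\lea K^{-23/12}$, which holds for each term of $|\Theta|^2$ separately.
\end{proof}

The main linear tool is a trilinear estimate. Suppose that $w$, $m$ and $W$ satisfy
\begin{equation}\label{hyp}
\|w\|+c^{-1}\|iw_t+\Delta w\|_{-1}+c^{-\frac12}\|m\|_{-\frac12}+c^{-\frac32}\|m_t\|_{-\frac32}\les W(t).
\end{equation}
We say that $\phi$ \emph{has rate} $\Gamma(t)$ if for all $t_1<t_2$,
$$\Big|\int_{t_1}^{t_2}\!\!\int m\bar\phi w\Big|\le\int_{t_1}^{t_2}\Gamma W^2\,dt+o(1)\big(W(t_1)^2+W(t_2)^2\big).$$

\begin{lemma}\label{lem:tri}
i) A function of the form \eqref{Theta} with $|a|+|b|\les1$ and $|\dot a|+|\dot b|\lea1$ has rate $C\gamma$. The sum $\sum_{i<j}\Theta_i$ has rate $C\gamma_{j-1}$.

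ii) Both $r_j$ and $\sum_{i\le j}r_i$ have a rate with $\int\Gamma\,dt\le1$.

iii) If $w$ is symmetric and $Pw=0$, then $\Theta_j$ has rate $C\eps\gamma_j$.

iv) If $\Pi_{j-1}m=0$, then $U_-$ has rate $1$.
\end{lemma}

\begin{proof}
Let $G=iw_t+\Delta w$ and $\mathcal R=(\tau+\Delta)^{-1}$, with $\tau$ real. Substituting $w=\mathcal RG-(i\partial_t-\tau)\mathcal Rw$ gives
\begin{equation}\label{nf}
\begin{aligned}
\int m\bar\phi w={}&-i\frac d{dt}\int m\bar\phi\,\mathcal Rw+\int m\bar\phi\,\mathcal RG\\
&+\int\big(im_t\bar\phi-m\,\ol{(i\partial_t-\tau)\phi}\big)\mathcal Rw.
\end{aligned}
\end{equation}
For $\tau=-\nu^2$ we have $\|\mathcal Rf\|_{s+2,\nu}\les\nu^{-2}\|f\|_{s,\nu}$. Use \eqref{mult} with $s=\frac12$ and $s=\frac32$. The last two integrals are then at most
$$C(c\nu)^{1/2}\big([\phi]_\nu+\nu^{-2}[\phi_t]_\nu\big)W^2,$$
and the boundary term is at most $C\nu^{-3/2}[\phi]_\nu W^2$. With $\nu=K_i$ this proves i), since $(cK)^{1/2}\sigma K^{7/12}\sim\gamma$.

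For ii) take $\phi=P_\nu r_i$. The elliptic gradient estimate gives $[\phi]_\nu\les\|\phi\|_\infty+\nu^{-2}\|\Delta\phi\|_\infty$. Write $\phi_t=i\Delta\phi-iP_\nu(i\partial_t+\Delta)r_i$. Apply \eqref{str} to $\phi,\Delta\phi,\Delta^2\phi$, and Sobolev embedding to the last term. After summation in $\nu$, the integral of the rate and the boundary coefficient are $\les K_i^{-1/20}$, by \eqref{cons}.

For iii) split $w=w_{\rm in}+w_{\rm out}$ according to the window. By Lemma~\ref{lem:triad},
$$\|\bar\Theta w_{\rm in}\|\les\eps^2\sigma K^{7/12}W,\qquad\|\bar\Theta w_{\rm in}\|_1\les\sigma K^{19/12}W.$$
Interpolating to $\cH^{1/2}$ gives the rate $C\eps\gamma$. For $w_{\rm out}$ use \eqref{nf} with $\tau=\lambda_\Phi^2$. Outside the window, $\|\mathcal Rf\|_{s+2,K}\les K^{-1}\|f\|_{s,K}$. Also $\|G\|_{-1,K}\le K\|G\|_{-1}$ and $[(i\partial_t-\tau)\Theta]_K\les cK\sigma K^{7/12}$. So the last two integrals in \eqref{nf} are $\les c\gamma W^2\le\eps\gamma W^2$. The boundary term is $\les\gamma K^{-1}W^2$.

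For iv) take $\tau=0$, and measure $m$ in $\cH^{-1}$ and $m_t$ in $\cH^{-2}$. The frequency restriction gains $\sK_{j-1}^{-2}$. Multiplication by $U_-$ or $\partial_tU_-$ costs only $C\sK_{j-1}$.
\end{proof}

Now let $(w,M')$ be a symmetric solution of \eqref{L} at the background $S_j$, starting from a time $t_0\in[0,t^*]$ and running in either direction. Decompose it as before. That is, $\Theta'=Pw$ has amplitudes $a',b'$ as in \eqref{Theta}. The function $F'$ solves \eqref{F} with $p=a'\bar b+a\bar b'$ and $F'(t_0)=\la M'(t_0),X\ra X$. Its amplitude $\mu'$ is defined by \eqref{mu}, and $(r',\vr')=(w-\Theta',M'-F')$. Put
$$B=1+\delta^{-1}\sup_{[0,t^*]}\big(\|(r,\vr)\|_\cZ+K^{-1/2}\|r\|_{1/2}\big)\les K^{1/100}.$$

\begin{prop}\label{prop:lin}
Consider the two cases
\begin{enumerate}
\item[(a)] $\sH=1-\Pi_{j-1}$, $\Pi_{j-1}M'=0$, and $e(t)=1$;
\item[(b)] $\sH=1$ and $e(t)=\exp(\gamma|t-t_0|)$.
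\end{enumerate}
Suppose that
$$|a'|+|b'|\les e,\quad|\mu'(t_0)|\les1,\quad\|(r',\vr')(t_0)\|_\cZ\lea\delta,\quad\|f\|+\|g\|_{1/2}\lea\delta e.$$
Then $\|(r',\vr')\|_\cZ\lea B\delta e$, and up to errors bounded by $K^{-1/4}e$,
\begin{equation}\label{lode}
\dot a'=-\gamma(\mu b'+\mu'b),\quad\dot b'=\gamma(\bar\mu'a+\bar\mu a'),\quad\dot\mu'=\gamma(a\bar b'+a'\bar b).
\end{equation}
The same holds when the background is the average of two admissible backgrounds.
\end{prop}

\begin{proof}
Every bound on the background used below survives averaging. By continuity we may assume $\|(r',\vr')\|_\cZ\le\sigma e$. The computation in Lemma~\ref{lem:adm}, together with $\|n\Phi\|+\|n\Psi\|\lea1$, gives $|\dot a'|+|\dot b'|\lea e$. So Lemma~\ref{lem:main} holds for $\Theta'$ and $F'$, with a factor $e$. The same computation gives \eqref{lode} with errors $\lea K^{-1/3}e+\sigma^{-1}\|(r',\vr')\|_\cZ$. It remains to bound the remainders. They solve
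\begin{align*}
ir'_t+\Delta r'&=P^\perp[nr'+(\re\vr')U+(\re\vr)\Theta']+f^*,\\
i\vr'_t&=cD(\vr'+2\sH\re(\bar Ur')+g^*),
\end{align*}
where
\begin{align*}
f^*&=P^\perp[f+n_-\Theta'+(\re F')r+(\re F)\Theta'+(\re F')\Theta+(\re F')U_-],\\
g^*&=g+\sH[2\re(\bar r\Theta')+2\re(\bar U_-\Theta')+\{2\re(\bar\Theta\Theta')\}].
\end{align*}

We claim that $f^*=(i\partial_t+\Delta)f_1+f_2$ and $cDg^*=(i\partial_t-cD)g_1+g_2$, where $Pf_1=0$, $\sH g_1=g_1$, and
\begin{equation}\label{harm}
\begin{aligned}
\|f^*\|_{-1}+\|f_1\|+K^{-1}\|f_1\|_\infty+\|f_2\|&\lea B\delta e,\\
\|g^*\|_{-1/2}+\|g_1\|_{-1/2}+\|g_2\|_{-1/2}&\lea B\delta e.
\end{aligned}
\end{equation}
We check this term by term, omitting the factor $e$.

1. The terms $f$, $n_-\Theta'$ and $(\re F')r$ are $\lea B\delta$ in $L^2$. The terms $g$ and $\bar r\Theta'$ are $\lea B\delta$ in $\cH^{1/2}$. They need no correction.

2. The term $P^\perp[(\re F)\Theta'+(\re F')\Theta]$ is a sum of terms $e^{-i\tau t}\phi(t)$ with $|\tau-\lambda_\Phi^2|\le2\omega\les cK$ and $\|\phi\|+\|\phi_t\|\lea K^{-13/12}$. By Lemma~\ref{lem:triad} iv), $\phi$ has no spectrum in the window. Take $f_1=e^{-i\tau t}(\tau+\Delta)^{-1}\phi$. Then $\|f_1\|+\|f_2\|\lea K^{-25/12}$. Summing \eqref{sogge} over unit intervals gives $\|f_1\|_\infty\les\|\phi\|$. The $\cH^{-1}$ bound follows from Hardy's inequality and $\|dF\|\|\Theta'\|_\infty+\|dF'\|\|\Theta\|_\infty\lea\delta$.

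3. For $(\re F')U_-$ take $f_1=\Delta^{-1}P^\perp[(\re F')U_-]$. Recall that $F'$ has angular momentum $L-1$ and that $\|U_-\|_{C^2}\lea1$. Integration by parts in $\varphi$ and Hardy's inequality give
$$\|F'U_-\|_{-s}\lea K^{-s}\|dF'\|\lea K^{-s-5/4},\qquad s=1,2.$$
Similarly, since $\cH^2$ is an algebra, $F'\partial_tU_-$ and $(F'_t+i\omega F')U_-$ are $\lea K^{-2-7/12}$ in $\cH^{-2}$. Finally $\|f_1\|_\infty\lea\|dF'\|$.

4. The term $2\re(\bar U_-\Theta')$ is a sum of terms $e^{-i\tau t}\phi$ with $|\tau|\sim K^2$ and $\|\phi\|_s+\|\phi_t\|_s\lea K^s\delta$ for $0\le s\le2$. Take $g_1=c\tau^{-1}e^{-i\tau t}D\sH\phi$.

5. The term in braces is a sum of terms $e^{i\tau t}\phi$ with $\tau\in\{0,\omega\}$. By Hardy's inequality, $\|\phi\|_{-1/2}+\|\phi_t\|_{-1/2}\lea\sigma^2K^{1/4}\lea\delta$. Take $g_1=-e^{i\tau t}cD(cD+\tau)^{-1}\sH\phi$.

This proves \eqref{harm}. Since $\|\vr\|\le K^{-1}$, it also gives
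$$\|nf_1\|\le(\|n_-\|_\infty+\|F\|_\infty)\|f_1\|+\|\vr\|\|f_1\|_\infty\lea B\delta e.$$
For $\tilde r=r'-f_1$ and $\tilde\vr=\vr'-g_1$ we have
\begin{align*}
\tfrac d{dt}\|\tilde r\|^2&=2\im\la(\re\vr')U+(\re\vr)\Theta'+nf_1+f_2,\tilde r\ra,\\
\tfrac d{dt}c^{-1}\|\tilde\vr\|_{-1/2}^2&=-4\int\re(\bar Ur')\im\tilde\vr+2c^{-1}\im\la D^{-1}g_2,\tilde\vr\ra.
\end{align*}
Let $\mathsf e=K_{j-1}^CB\delta e$ with $C$ large, and let $W^2=\|\tilde r\|^2+c^{-1}\|\tilde\vr\|^2_{-1/2}+\mathsf e^2$. The pairs $(\tilde r,\re\vr')$ and $(r',\im\tilde\vr)$ satisfy \eqref{hyp}. This follows from the equations, \eqref{harm}, Lemma~\ref{lem:adm}, and the product bounds
\begin{gather*}
\|nr'\|_{-1}\les\|n\|_{L^3}\|r'\|,\qquad\|\bar Ur'\|_{-1/2}\les\|U\|_1\|r'\|,\\
\|m\phi\|_{-1}\les\|m\|_{-1/2}\|\phi\|_1.
\end{gather*}
By \eqref{cons}, the pair $(\tilde r,\gamma e\re\vr)$ satisfies \eqref{hyp} as well. The function $\Theta'/(\gamma e)$ has rate $C$ by Lemma~\ref{lem:tri} i), and this handles the term $(\re\vr)\Theta'$.

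Apply Lemma~\ref{lem:tri} to $U=U_-+\Theta+r$. For $U_-$ use part iv) in case (a), and parts i), ii) in case (b). We obtain
$$W(t)^2\le C\mathsf e(t)^2+C\Big|\int_{t_0}^t(\eps\gamma+\gamma_*+\Gamma)W^2\Big|,\qquad\int\Gamma\les1,$$
where $\gamma_*=0$ in case (a) and $\gamma_*=\gamma_{j-1}$ in case (b). In case (a), Gronwall's inequality costs $\exp(C\eps\gamma T_j)\le K_{j-1}$, by the choice of $\eps$. In case (b) we have $C(\eps\gamma+\gamma_*)\le\gamma$, while $\mathsf e^2$ grows at the rate $2\gamma$. Hence $W\les\mathsf e$.
\end{proof}

\section{Nonlinear estimates}

We state the three results of this section and then prove them. They hold for all data \eqref{data}, uniformly in $J$.

\begin{prop}\label{prop:adm}
Level $j$ is admissible on $[0,T_j]$, and on this interval
$$\|(r,\vr)\|_\cZ+K^{-2}\|r\|_2\lea\delta,\qquad|a|^2+|b|^2=1+\eta^2+O(K^{-1/4}),\qquad|\mu|\le2.$$
\end{prop}

The unstable coordinate of \eqref{ode} at $(1,0,0)$ is $y=\bar b+\mu$, and $y_j(0)=\zeta_j$. We say that level $j$ is \emph{quiet} on an interval if $|y_j|\le K_j^{-1/6}$ there. We say that it \emph{decays} if $|y_j(t)|\geq K_j^{-1/6}$ for some $t\le T_{j+1}$.

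\begin{lemma}\label{lem:ode}
i) If level $j$ is quiet on $[0,t_1]\subset[0,T_j]$, then on this interval
\begin{equation}\label{quiet}
|a-1|\le K^{-1/8+o(1)},\qquad|b-\eta e^{-\gamma t}|+|\mu+\eta e^{-\gamma t}|\les K^{-1/6}.
\end{equation}

ii) At the first time when $|y|=K^{-1/6}$ we have $\frac d{dt}|y|>0$.

iii) We always have $|b|\les\eta$ on $[0,2/\gamma]$. If the level decays, then $|b(t_2)|\geq1/(3\log K)$ for some $t_2\le2T_{j+1}$.
\end{lemma}

\begin{prop}\label{prop:transfer}
Let $z^0=(u^0,N^0)$ and $z^1=(u^1,N^1)$ be solutions with data \eqref{data} which differ only in $\zeta_J$. Suppose that every level $i$ of $z^0$ is quiet on $[0,T_i]$. If level $j$ of $z^1$ decays, where $2\le j\le J$, then level $j-1$ of $z^1$ decays.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:adm}]
We use induction on $j$ and continuity in time. So assume admissibility on $[0,t^*]$. The system \eqref{ode} conserves $|a|^2+|b|^2$ and $|\mu|^2-|b|^2$. This gives the bounds for the amplitudes.

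The equations \eqref{rem} have the form treated in case (a) of Proposition~\ref{prop:lin}. The coefficient $U$ is replaced by $U_-+\Theta$ or by $U_-+\Theta+r/2$, and Lemma~\ref{lem:tri} covers both. The three terms responsible for the factor $B$, namely $(\re\vr)\Theta'$, $(\re F')r$ and $\bar r\Theta'$, do not occur. So that proof gives $\|(r,\vr)\|_\cZ\lea\delta$.

For the second derivatives, apply case (a) with $t_0=0$ to
$$(w,M')=K^{-2}(\partial_tU_j,\sH\partial_tN_j).$$
This pair solves \eqref{L} with $f=K^{-2}(\Pi_{j-1}n_t)U$ and $g=K^{-2}\sH\partial_tg_j$. We have
$$w=iK^{-2}(\Delta\Theta+\Delta r+\Delta U_--nU).$$
Hence $|a'|+|b'|\les1$ and $\|r'-iK^{-2}\Delta r\|\lea K^{-2}$. The quantities $\|f\|$, $\|g\|_{1/2}$, $\|r'(0)\|$ and $\|M'(0)\|_{-1/2}$ are all $\lea K^{-2}$. The proposition shows that $B_2=\sup K^{-2}\|r\|_2/\delta$ satisfies $B_2\lea B$. By the first step and interpolation, $B\lea1+B_2^{1/4}$. Therefore $B_2\lea1$, which improves \eqref{adm}.
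\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ode}]
Let $x=\bar b-\mu$ and $y^*(t)=\max(K^{-1/6},\sup_{[0,t]}|y|)$. Work up to the time when $y^*=1/\log K$, and assume $|x|\le3(\eta+y^*)$. By \eqref{ode},
$$|a-1|\les\gamma T_j(\eta+y^*)^2+K^{-1/4}.$$
Since $\eta^3=K^{-3/16}$ and $\gamma T_j\les A^3\log K$, it follows that
$$|\dot y-\gamma y|+|\dot x+\gamma x|\les\gamma|a-1|(\eta+y^*)+K^{-1/4}=o(1)\gamma y^*.$$
Thus $|x-2\eta e^{-\gamma t}|\le K^{-1/6}+o(1)y^*$. This justifies the assumption on $x$ and proves i) and ii). Once $|y|$ reaches $K^{-1/6}$, it grows at a rate between $\gamma/2$ and $2\gamma$ until it equals $1/\log K$. This takes time less than $\log K/\gamma<T_{j+1}$, and iii) follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:transfer}]
Write $K=K_j$, $k=K_{j-1}$ and $T=T_j$. A subscript ``$-$'' marks the quantities attached to the index $j-1$. The symbol $\lea$ refers to level $j$, so it allows powers of $k$. Estimates at level $j-1$ lose at most $k^{1/1000}$. Note that $e^{-\gamma_-T}=K^{-5}$.

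Suppose that level $j-1$ of $z^1$ does not decay. Then it is quiet on $[0,T]$ for both solutions. Let $S=(V,\mathcal N)=\frac12(S^0_{j-1}+S^1_{j-1})$. Its amplitudes $a_-,b_-,\mu_-$ satisfy \eqref{quiet} at level $j-1$.

\smallskip
\emph{Step 1: two solutions of the linearized system.} Let $(w,M')$ solve \eqref{L} at $S$, with $\sH=1$ and no sources, backward from $t=T$. At that time let its remainders vanish, and let its amplitudes at level $j-1$ be $(a',b',\mu')=e^{-\gamma_-T}(0,1,-1)$.

While $|a'|+|b'|\le10e^{-\gamma_-t}$, case (b) of Proposition~\ref{prop:lin} applies. By \eqref{quiet}, the coefficient matrix of \eqref{lode} has norm $\gamma_-(1+O(\eta_-))$, so this bound persists on $[0,T]$. The first equation in \eqref{lode} gives $|a'|\le k^{o(1)}\eta_-e^{-\gamma_-t}$. The other two then show that $b'$ and $-\mu'$ equal $e^{-\gamma_-t}(1+O(k^{-1/8+o(1)}))$. Inserting this in the first equation, we find
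\begin{equation}\label{prod}
\begin{aligned}
\re(\bar b_-b')&=\eta_-e^{-2\gamma_-t}+O(k^{-1/6+o(1)}),\\
\re(\bar a_-a')&=-\eta_-e^{-2\gamma_-t}+O(k^{-1/6+o(1)}).
\end{aligned}
\end{equation}
By Lemma~\ref{lem:reg} ii),
\begin{equation}\label{adj}
\cY(w,M')\lea e^{-\gamma_-t}.
\end{equation}

Let $G$ be the average in $\varphi$ of $2\re(\bar Vw)$. Write
$$\bar Vw=\bar\Theta_-\Theta'+\bar Vr'+\ol{(V-\Theta_-)}\,\Theta'.$$
By Proposition~\ref{prop:lin} and \eqref{Tb}, the last two terms are $O(k^{-7/4+1/200})$ in $L^2$. For the first term use \eqref{prod} and $\sigma_-^2k^{7/12}k^{-1/6}=k^{-7/4+o(1)}$. We obtain
\begin{equation}\label{G}
G=2\sigma_-^2\eta_-e^{-2\gamma_-t}q_-+O_{L^2}(k^{-7/4+1/200}).
\end{equation}

The difference $(U^*,N^*)=S^1_{j-1}-S^0_{j-1}$ also solves \eqref{L} at $S$. Its data vanish and its source is $g^1_{j-1}-g^0_{j-1}$. By Lemma~\ref{lem:sync}, \eqref{Tb} and Proposition~\ref{prop:adm}, for each of the two solutions,
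$$\|g_{j-1}\|_{1/2}\lea\|U_-v\|+\|v\|^2+K^{-10}\lea\delta.$$
Normalize the difference so that its source has size $\delta_-$, and apply case (b) forward in time. The same continuity argument gives
\begin{equation}\label{diff}
\|(U^*,N^*)\|_\cZ\lea\delta e^{\gamma_-t},\qquad\|U^*\|_{1/2}\lea\delta^{3/4}e^{\gamma_-t}.
\end{equation}
The second bound uses interpolation with $\|U^*\|_2\lea1$.

\smallskip
\emph{Step 2: the signal is small.} Consider the symplectic pairing
$$\mathcal I(t)=\im\la u^1-u^0,w\ra+\tfrac1{2c}\im\la D^{-1}(N^1-N^0),M'\ra.$$
By \eqref{adj}, $|\mathcal I(T)|\lea K^{-5}$. Since $z^1(0)-z^0(0)$ is a small multiple of $(0,X_J)$, we also have $|\mathcal I(0)|\lea K^{-3}$.

The difference $z^1-z^0$ solves \eqref{L} at $S$ with quadratic sources $f,g$. Direct differentiation gives
$$\dot{\mathcal I}=-\re\la f,w\ra-\tfrac12\int gm'.$$
Let $(v^i,M^i)$ be level $j$ of $z^i$, and let $m^i=\re M^i$. By Lemma~\ref{lem:sync}, up to terms which contribute $\lea K^{-10}$ to $\dot{\mathcal I}$,
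\begin{align*}
f&=m^1v^1-m^0v^0+\tfrac12(m^0+m^1)U^*+\tfrac12(v^0+v^1)\re N^*,\\
g&=|v^1|^2-|v^0|^2+\re\big(\ol{(v^0+v^1)}U^*\big).
\end{align*}
We drop the superscripts. By \eqref{Tb}, \eqref{Fb}, \eqref{adj} and Proposition~\ref{prop:adm},
$$\|vm'\|\lea\delta e^{-\gamma_-t},\qquad\|v\bar w\|_{1/2}+\|F\bar w\|\lea K^{1/2}\delta e^{-\gamma_-t}.$$
Together with \eqref{diff}, these bounds show that the terms
$$\vr v,\quad Fr,\quad\vr U^*,\quad FU^*,\quad vN^*,\quad|v|^2-|\Theta|^2,\quad\bar vU^*$$
contribute $\lea K^{1/2}\delta^2+\delta^{7/4}\les K^{-3}$. The terms $(\re F)\Theta$ and $\sigma^2a\bar b\Phi\bar\Psi$ have angular momenta of size at least $K/2$, and their $L^2$ norms are $\lea K^{-13/12}$. After two integrations by parts in $\varphi$, they too contribute $\lea K^{-3}$.

What remains of $g$ is the difference of the two values of $\sigma^2(|a|^2|\Phi|^2+|b|^2|\Psi|^2)$. Since $z^0$ is quiet, Proposition~\ref{prop:adm} shows that this difference equals
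$$\sigma^2|b^1|^2q+O(\sigma^2K^{-1/8})(|\Phi|^2+|\Psi|^2).$$
Note that $\int|m'|(|\Phi|^2+|\Psi|^2)\lea K^{-2/3}$.

We next smooth $|b^1|^2$. Convolve it with a nonnegative mollifier $\chi$ supported in $[0,K^{-1/10}]$. Multiply the result by a smooth cutoff which vanishes for $t\le1/(2\gamma)$ and equals one for $t\geq1/\gamma$. Call the product $\theta\geq0$. By \eqref{ode} and Lemma~\ref{lem:ode} iii), $|\theta-|b^1|^2|\lea K^{-1/10}$. Applying \eqref{ode} three times gives
$$|\partial_t^3(\chi*|b^1|^2)|\les\gamma^3+\gamma^2K^{-1/4}K^{1/5}.$$
So the first three derivatives of $\theta$ are at most $k^{o(1)}$. Integrating $\dot{\mathcal I}$ over $[0,T]$ and dividing by $\sigma^2\geq K^{-13/6}$, we conclude that
\begin{equation}\label{upper}
\mathcal J:=\int_0^T\theta(t)\la q,m'\ra\,dt\qquad\text{satisfies}\qquad|\mathcal J|\lea K^{-2/3-1/10}.
\end{equation}

\smallskip
\emph{Step 3: the signal is not small.} The average $m^\circ$ of $m'$ in $\varphi$ solves
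$$m^\circ_{tt}+c^2D^2m^\circ=-c^2D^2G,$$
with zero data at $t=T$. Let $\psi$ solve $\psi_{tt}+c^2D^2\psi=\ddot\theta q$ with zero data at $t=0$. Then $\psi-\theta q$ solves the wave equation with source $-c^2D^2(\theta q)$. By duality,
$$\mathcal J=\int_0^T\la\psi-\theta q,G\ra\,dt.$$
Since $|G|\lea d^2$, the term $\theta q$ contributes $\lea K^{-4/3}$. By Lemma~\ref{lem:triad} ii), $\|q\|_{-2}\le K^{-2/3}k^{o(1)}$. One integration by parts in Duhamel's formula gives
$$\|\psi\|+\|\psi_t\|_{-1}\les c^{-2}\|q\|_{-2}\sup|\partial_t^3\theta|\le K^{-2/3}k^{o(1)}.$$

Let $\tau=2\gamma_-$, and write $\widehat\psi=\int_0^Te^{-\tau t}\psi\,dt$ and $\widehat\theta=\int_0^Te^{-\tau t}\theta\,dt$. Since $e^{-\tau T}=K^{-10}$,
$$\widehat\psi=\tau^2\,\widehat\theta\,(\tau^2+c^2D^2)^{-1}q+O_{L^2}(K^{-9}).$$
By the resolvent identity and Lemma~\ref{lem:couple},
\begin{align*}
|\la(\tau^2+c^2D^2)^{-1}q,q_-\ra|&\geq c^{-2}|\la D^{-2}q,q_-\ra|-\tau^2c^{-4}\|q\|_{-2}\|q_-\|_{-2}\\
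&\gtrsim K^{-2/3}k^{1/2}.
\end{align*}

Now we use positivity. Level $j$ of $z^1$ decays. By Lemma~\ref{lem:ode} iii) and $|\dot b|\les\gamma$, we have $\theta\geq k^{-o(1)}$ on a subinterval of $[0,2T_{j+1}]$ of length $k^{-o(1)}$. Whatever happens afterwards, $\theta\geq0$. Therefore
$$\widehat\theta\geq k^{-o(1)}e^{-4\gamma_-T_{j+1}}=k^{-20/A-o(1)}\geq k^{-1/100}.$$
Also $\sigma_-^2\eta_-k^{1/2}\geq k^{-7/4+1/48}$. So \eqref{G} yields
\begin{align*}
|\mathcal J|&\geq K^{-2/3}k^{-7/4}\big(C^{-1}k^{\frac1{48}-\frac1{100}}-k^{\frac1{200}+o(1)}\big)-K^{-1}\\
&\geq K^{-2/3}k^{-2}.
\end{align*}
Since $A$ is large, this contradicts \eqref{upper}.
\end{proof}

\section{Non-uniqueness and ill--posedness}

We prove Theorems~\ref{thm:main} and \ref{thm:ill} together.

Fix $J$. We first find $\zeta$ for which every level $j\le J$ is quiet on $[0,T_j]$. Put $\tilde y_j(t)=K_j^{1/6}y_j(t)$ for $t\le T_j$, and $\tilde y_j(t)=e^{t-T_j}\tilde y_j(T_j)$ for $t>T_j$. Regular solutions are unique, and their bounds are uniform in $\zeta$. Hence $\tilde y=(\tilde y_1,\dots,\tilde y_J)$ is continuous in $(t,\zeta)$.

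Suppose that for every $\zeta$ there is a first time $t(\zeta)$ at which $\max_j|\tilde y_j|=1$. By Lemma~\ref{lem:ode} ii), a coordinate which reaches modulus one exceeds it immediately afterwards. So $t(\zeta)$ is continuous. Then $\tilde y(0)\mapsto\tilde y(t(\zeta))$ retracts the closed unit polydisc onto its topological boundary, contrary to Brouwer's theorem. The required parameter therefore exists. Call it $\zeta^J$, and call the solution $z^{0,J}$.

Replace the last coordinate of $\zeta^J$ by $K_J^{-1/6}$, and call the new solution $z^{1,J}$. Its level $J$ decays by definition. By Proposition~\ref{prop:transfer} and downward induction, all of its levels decay.

Define
$$\mathcal O_j(z)=\sigma_j^{-1}\sup_{0\le t\le T_j}|\la u(t),\Psi_j\ra|.$$
We have $|\la U_{j-1},\Psi_j\ra|\lea K_j^{-2}$. So Lemma~\ref{lem:sync} gives $\mathcal O_j=\sup|b_j|+O(K_j^{-1/2})$. By Lemma~\ref{lem:ode},
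\begin{equation}\label{gap}
\mathcal O_j(z^{0,J})\le2\eta_j<\frac1{4\log K_j}\le\mathcal O_j(z^{1,J}),\qquad j\le J.
\end{equation}
Let $2\eta_1<\xi<1/(4\log K_1)$. Move the last coordinate of $\zeta$ along the segment between its two values. By the intermediate value theorem, we get a solution $z^{\xi,J}$ with $\mathcal O_1(z^{\xi,J})=\xi$.

Choose a subsequence of $J$ along which each coordinate of $\zeta^J$ converges. The data of $z^{0,J}$, $z^{1,J}$ and all the $z^{\xi,J}$ then converge to one and the same limit in $\cH^s\times\cH^{s-1/2}$, for every $s<\frac{13}{12}$. For a given $s$, the limit is as small as we wish when $K_1$ is large.

By Proposition~\ref{prop:global}, the solutions are bounded in $L^\infty([0,1];\cH^s\times\cH^{s-1})$ for every $s<\frac{13}{12}$. The equations bound their time derivatives in $\cH^{-1}\times\cH^{-1}$. For each $\xi$, and for the indices $0$ and $1$, the Arzel\`a--Ascoli theorem gives a further subsequence converging in $C([0,1];\cH^s\times\cH^{s-1})$ for all $s<\frac{13}{12}$. The convergence is strong in the energy space. So the limits $z^0,z^1,z^\xi$ solve \eqref{Z} with $g=0$, and they conserve mass and energy.

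These solutions have the same data. Since $\mathcal O_1(z^\xi)=\xi$, the $z^\xi$ are pairwise distinct. By \eqref{gap}, $z^0$ and $z^1$ differ on $[0,T_j]$ for every $j$, and $T_j\to0$. Undoing the scaling, with $R=c$, proves both theorems.\qed

\section{Appendix}

We recall some classical facts about Bessel functions. The zeros $\lambda_{l,p}$ increase with $l$, and $\lambda_{l,p+1}-\lambda_{l,p}\geq\pi$. Let $A_p$ be the normalized Dirichlet eigenfunctions of $-\partial_y^2+2y$ on $(0,\infty)$, with eigenvalues $2\alpha_p$, where $\alpha_1<\alpha_2<\cdots\to\infty$. The virial identity gives $\int yA_p^2=\frac23\alpha_p$. For fixed $p$, Olver's uniform asymptotics \cite{Ol} give
\begin{equation}\label{airy}
\begin{gathered}
\lambda_{l,p}=l+\tfrac12+\alpha_pl^{1/3}+O(l^{-1/3}),\qquad l^{-1/3}R_{l,p}(1-l^{-2/3}y)\to A_p(y),\\
|R_{l,p}|+l^{-2/3}|R_{l,p}'|\les_pl^{1/3}|x|\,e^{-2l^{2/3}d}
\end{gathered}
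\end{equation}
as $l\to\infty$. We also need an elementary lemma.

\begin{lemma}\label{lem:sturm}
Let $y$ be a real solution of $y''+Wy=0$ on an interval $I$. Suppose that $W$ is monotone, $W_0\le W\le4W_0$, and $W_0|I|^2\geq100$. Then $\sup_Iy^2\les|I|^{-1}\int_Iy^2$.
\end{lemma}

\begin{proof}
The quantity $y^2+y'^2/W$ varies by at most a factor of four on $I$. By Sturm comparison, the interval between the first and last zeros of $y$ covers at least a third of $I$. On this interval $\int y'^2=\int Wy^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:triad}]
The functions $A_p(2^{2/3}y)$ are complete in $L^2(0,\infty)$. So we can fix $p_*$, and the sign of $A_{p_*}$, such that $\int A_1(y)A_2(y)A_{p_*}(2^{2/3}y)\,dy>0$.

Given $\eps$, choose integers $p_0\ll q_0\ll h\ll Q$, each large in terms of $\eps$ and the preceding ones, with $Q$ even. Let $\rho_p=(\alpha_p-\alpha_1)/(\alpha_2-\alpha_1)$. By uniform recurrence of torus translations, the integers $\iota$ with
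$$\operatorname{dist}(\rho_p\iota,\Z)\le1/Q\quad\text{for all }p\le p_0$$
have bounded gaps. For a large such $\iota$, put $\varkappa=2h-1+Q\iota$. Choose $K\equiv h$ mod $Q$ within distance $Q$ of $\big((\varkappa-c_*)/(\alpha_2-\alpha_1)\big)^3$, and let $\ell=K-\varkappa$. We can arrange that $K_*\le K\le2K_*$. Note that $L$ is odd.

i) By \eqref{airy}, $\lambda_\Phi-\lambda_\Psi=c_*+O(K^{-1/3})$ and $(\lambda_\Phi+\lambda_\Psi)/\lambda_X=1+O(K^{-2/3})$. The angular momenta are $K$, $1-\ell$ and $L-1$, which lie in the stated classes. The radial factor of $\kappa$ is $\sim K^{1/3}$ by the choice of $p_*$. The angular factor is $\|Y_\Phi Y_\Psi\|_{L^2(S^2)}\sim K^{1/4}$.

ii) The pointwise bound follows from \eqref{airy} and the explicit harmonics. For $\phi\in\cH^2$, the function $\phi/d$ is an average of the radial derivative of $\phi$. So it is bounded in $H^{1/2}(S^2)$ on each sphere of radius at least $\frac12$. The integral $K^{1/2}\int_{S^2}|f|^2e^{-K^{1/2}|x_3|}$ is at most $K^{1/2}\|f\|^2_{L^2}$. By the trace theorem it is also $\les_\vartheta\|f\|^2_{H^{1/2+\vartheta}}$. Interpolation bounds it by $K^{o(1)}\|f\|_{H^{1/2}}^2$. Integrating in the radius gives the claim.

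iii) Write $f=f_1+f_2$, where $f_1$ collects the radial indices $p>p_0$. For each degree $l$, at most one $\lambda_{l,p}$ lies in the window. The function $y(s)=sR_{l,p}(s)$ solves $y''+Wy=0$ with $W=\lambda_{l,p}^2-l(l+1)/s^2$. If $p>p_0$, then $W(1)\gtrsim\alpha_{p_0}K^{4/3}$ by \eqref{airy}. Lemma~\ref{lem:sturm} gives $y^2\les K^{2/3}/\alpha_{p_0}$ for $1-s\le C^{-1}\alpha_{p_0}K^{-2/3}$. By orthogonality of the spherical harmonics,
$$\|\mathsf wf_1\|^2\le\|e^{-K^{2/3}d}f_1\|^2\les\alpha_{p_0}^{-1}\|f_1\|^2.$$

The function $f_2$ involves at most $p_0$ eigenspaces, one for each $p$. We claim that each of its components, of degree $l$ and angular momentum $\sm$, satisfies $l-|\sm|\geq q_0$. By \eqref{airy} and the choice of $\iota$,
$$l=K-\rho_p\varkappa+O(1+\rho_p)\equiv h-2h\rho_p+O(1+\rho_p)\pmod Q.$$
Thus, modulo $Q$ and up to $O(1+\rho_p)$, the number $l-|\sm|$ equals $-2h\rho_p$ if $\sm>0$, and $2h(1-\rho_p)$ if $\sm<0$. This proves the claim except when $p=1$ and $\sm>0$, or $p=2$ and $\sm<0$. In these cases $l=K$ or $l=\ell$, respectively. Since $Pf=0$, the congruence for $\sm$ then forces $l-|\sm|\geq Q$.

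Let $\vartheta$ be the polar angle. The polar factor of such a harmonic, multiplied by $\sqrt{\sin\vartheta}$, solves $y''+Wy=0$ with
$$W=(l+\tfrac12)^2-(\sm^2-\tfrac14)/\sin^2\vartheta,\qquad W(\pi/2)\gtrsim q_0K.$$
Lemma~\ref{lem:sturm} gives $y^2\les(K/q_0)^{1/2}$ for $|\vartheta-\frac\pi2|\le C^{-1}(q_0/K)^{1/2}$. By orthogonality in $\sm$, we get $\|\mathsf wf_2\|^2\les p_0q_0^{-1/2}\|f_2\|^2$. This proves iii).

iv) The products $Y_X\Phi$ and $\ol{Y_X}\Psi$ have angular momenta of size about $3K$, so their spectrum lies above the window. The product $Y_X\Psi$ has angular momentum $K$. The only eigenfunction in the window with this momentum is $\Phi$. The product $\ol{Y_X}\Phi$ has angular momentum $1-\ell$, and parity $(-1)^\ell$ under $x\mapsto-x$. By \eqref{airy}, the eigenvalues in the window with $l\geq\ell-1$ are $\lambda_{K,1}$ and $\lambda_{\ell,2}$. The first is excluded by parity, since $K-\ell$ is odd. The second gives $\Psi$. Radial factors change neither momentum nor parity.
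\end{proof}

\begin{lemma}\label{lem:couple}
For consecutive triads, with $K=K_j$ and $k=K_{j-1}$,
$$|\la D^{-2}q_j,q_{j-1}\ra|\sim K^{-2/3}k^{1/2}.$$
\end{lemma}

\begin{proof}
The function $\phi=D^{-2}q_{j-1}$ is axisymmetric, vanishes on the boundary, and satisfies $\|\phi\|_{C^2}\le k^C$. Let $\phi_0$ be its inward normal derivative on the equator. Then $\phi=d\,(\phi_0+O(k^C(d+|x_3|)))$. By \eqref{airy},
$$\la q_j,\phi\ra=\big(\tfrac23(\alpha_2-\alpha_1)+o(1)\big)K^{-2/3}\phi_0+O(k^CK^{-7/6}).$$
We have $\phi_0=\int\mathcal P(x)q_{j-1}(x)\,dx$, where $\mathcal P(x)=\frac{1-|x|^2}{4\pi|x-e_1|^3}$ is the Poisson kernel. On each sphere, $\mathcal P$ has angular integral one, and its moment of order $\frac12$ about $e_1$ is $O(d^{1/2})$. At level $j-1$, the functions $|Y_\Phi|^2$ and $|Y_\Psi|^2$ have $C^{1/2}$ norm $O(k^{3/4})$. Hence
$$\phi_0=|Y_\Psi(e_1)|^2-|Y_\Phi(e_1)|^2+O(k^{3/4}k^{-1/3}).$$
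Since $Y_\Psi(e_1)=0$ and $|Y_\Phi(e_1)|^2\sim k^{1/2}$, the lemma follows.
\end{proof}

\end{document}
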